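\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The $T1$ theorem without energy]{A note on the two weight $T1$ theorem without energy conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n-1\leq\alpha<n$ we prove the two weight $T1$ theorem for all standard $\alpha$-fractional singular integrals in $\mathbb{R}^n$ and all pairs of measures, with no energy or other side condition. In particular we characterize the two weight inequality for the Cauchy transform in the plane. For $0\leq\alpha<n-1$ we show that the same statement is false, even for strongly elliptic operators.
\end{abstract}

\maketitle
\tableofcontents

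\section{Introduction}

Our starting point is a theorem of Sawyer, Shen and Uriarte-Tuero \cite{SaShUr1}, in the form quoted in \cite[Theorem 1]{SaShUr2}. The notions that we use are defined in Section \ref{removal}.

\begin{theorem}[\cite{SaShUr1}]\label{old}
Let $0\leq\alpha<n$. Let $\sigma,\omega$ be locally finite measures on $\mathbb{R}^n$ that share no point mass and satisfy the $\alpha$-energy condition and its dual. Then a standard strongly elliptic $\alpha$-fractional singular integral maps $L^2(\sigma)$ to $L^2(\omega)$ exactly when both $\mathcal{A}_2^\alpha$ conditions, both cube testing conditions and the weak boundedness property hold.
\end{theorem}

Common point masses were later admitted, under additional punctured Muckenhoupt conditions \cite{SaShUr4}, and weak boundedness was removed \cite{SaShUr5}. The energy conditions remained, and \cite[Conjecture 2]{SaShUr4} asserts that they too can be dropped.

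For the Hilbert transform this is the conjecture of Nazarov, Treil and Volberg \cite{NTV2}, proved in \cite{LaSaShUr}, \cite{Lac} and \cite{Hyt}. It is also known for elliptic and gradient elliptic kernels on the line \cite{SaShUr6}. In higher dimensions the known cases restrict the measures. One may assume that both are doubling or suitably dispersed \cite{AlSaUr}, \cite{LaWi}, \cite{SaShUr4}. For the Cauchy and Riesz transforms one may instead assume that one measure lies on a line or circle \cite{LaSaShUrWi}, on a $C^{1,\delta}$ curve \cite{SaShUr3}, or, most recently, on a $C^{1,\mathrm{Dini}}$ curve \cite{LiShSaWi}. For nondoubling measures these proofs recover the energy conditions from an energy reversal. That route is closed in general: reversal fails for the classical singular integrals \cite{SaShUr2}, and the energy conditions are not even necessary for boundedness \cite{SaShUr6}, \cite{Saw}.

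In this note we determine exactly for which $\alpha$ the energy hypothesis can be deleted from Theorem \ref{old}.

\begin{theorem}\label{main}
Let $0\leq\alpha<n$.
\begin{enumerate}
\item If $\alpha\geq n-1$, then for every standard $\alpha$-fractional singular integral and all locally finite measures $\sigma,\omega$, common point masses allowed, the operator norm satisfies
\[
\mathfrak{N}\lesssim\sqrt{\mathcal{A}_2^\alpha+\mathcal{A}_2^{\alpha,*}}+\mathfrak{T}+\mathfrak{T}^*.
\]
For strongly elliptic operators the two sides are comparable.
\item If $\alpha<n-1$, there are a standard strongly elliptic operator and measures without common point masses for which the $\mathcal{A}_2^\alpha$, testing and weak boundedness conditions all hold, while $\mathfrak{N}=\infty$.
\end{enumerate}
\end{theorem}

Part (1) covers all Calder\'on--Zygmund kernels on the line with the standard gradient bound. Taking $n=2$ and $\alpha=1$ gives the following.

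\begin{corollary}
Let $\sigma,\omega$ be any locally finite measures on $\mathbb{C}$. The truncations of the Cauchy transform $\mathcal{C}_\sigma f(z)=\int\frac{f(w)}{z-w}d\sigma(w)$ are uniformly bounded from $L^2(\sigma)$ to $L^2(\omega)$ if and only if
\[
|Q|_\omega\int_{\mathbb{C}\setminus Q}\frac{d\sigma(w)}{(\ell(Q)+\dist(w,Q))^2}\leq C,
\qquad
\int_Q|\mathcal{C}_\sigma\mathbf{1}_Q|^2d\omega\leq C|Q|_\sigma
\]
for all squares $Q$ and all truncations, and the same holds with $\sigma$ and $\omega$ interchanged.
\end{corollary}

Part (2) carries the negative results of \cite{SaShUr2}, \cite{SaShUr6} and \cite{Saw} from the failure of a method to the failure of the $T1$ theorem itself. Our kernel is not of convolution type and has limited smoothness, so the $T1$ problem for the Riesz transforms with $\alpha<n-1$ is \emph{not} settled here. In that range we do show that the energy conditions can be replaced by Muckenhoupt conditions with heavier tails.

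The key to part (1) is the following. The $\mathcal{A}_2^\alpha$ conditions do not control sums of \emph{squares} of Poisson integrals, as in the pivotal condition \cite{LaSaUr}. They do control \emph{mixed} sums, in which one Poisson integral comes from inside a cube and the other from outside it. After we subtract from $f$ a Poisson average of its own dyadic averages, the squares that remain can be reduced to mixed sums. This argument, given in the appendix, uses neither functional energy nor Lacey's size lemma. The reduction to it relies on the random grids and surgery of Nazarov, Treil and Volberg \cite{NTV1}, \cite{NTV2}.

\section{Removal of the energy conditions}\label{removal}

Put $d=n-\alpha$. Cubes are half open with sides parallel to the axes, distances are measured in the $\ell^\infty$ norm, and $|E|_\sigma=\sigma(E)$.

A real kernel $K$ is \emph{smooth of order} $\kappa>0$ if the functions
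\[
(u,v)\mapsto t^dK(x+tu,y+tv),\qquad x\neq y,\quad t=|x-y|,
\]
are uniformly bounded in the H\"older space $C^\kappa$ on $|u|,|v|\leq\frac14$. For integer $\kappa$ this means $C^{\kappa-1,1}$. The \emph{standard} kernels are those that are smooth of some order $\kappa>1$. A finite vector of kernels is \emph{strongly elliptic} if for each open orthant $V$, some linear combination $K^V$ of its components satisfies $|K^V(x,x+z)|\geq c|z|^{-d}$ for all $x$ and all $z\in V$.

Fix a smooth $0\leq\eta\leq1$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Truncate $K$ by the factors $\eta(|x-y|/t_2)-\eta(|x-y|/t_1)$, $0<t_1<t_2$, and write $T_\sigma f(x)=\int K(x,y)f(y)\,d\sigma(y)$ for any truncation. Let $\mathfrak{N},\mathfrak{T},\mathfrak{T}^*$ be the best constants, uniform over truncations and cubes, in
\begin{gather*}
\|T_\sigma f\|_{L^2(\omega)}\leq\mathfrak{N}\|f\|_{L^2(\sigma)},\\
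\int_Q|T_\sigma\mathbf{1}_Q|^2d\omega\leq\mathfrak{T}^2|Q|_\sigma,\qquad
\int_Q|T^*_\omega\mathbf{1}_Q|^2d\sigma\leq(\mathfrak{T}^*)^2|Q|_\omega .
\end{gather*}
For vectors these are taken componentwise. The quantity $D(y,Q)\equiv\ell(Q)+\dist(y,Q)$ decreases when $Q$ shrinks. For $s>0$ define
\[
\mathcal{A}_2^\alpha(s)\equiv\sup_Q\frac{|Q|_\omega}{\ell(Q)^{d-s}}\int_{\mathbb{R}^n\setminus Q}\frac{d\sigma(y)}{D(y,Q)^{d+s}},
\]
and define $\mathcal{A}_2^{\alpha,*}(s)$ by interchanging the measures. The case $s=d$ gives the usual constants $\mathcal{A}_2^\alpha,\mathcal{A}_2^{\alpha,*}$ with holes \cite{Hyt}, \cite{SaShUr4}. We abbreviate $A\equiv\mathcal{A}_2^\alpha(s)+\mathcal{A}_2^{\alpha,*}(s)$, and begin with a well known estimate.

\begin{lemma}\label{annuli}
For $\beta,t>0$ the kernels
\[
\Big(\frac{|x-y|}{t}\Big)^{\beta}\frac{\mathbf{1}_{\{0<|x-y|\leq t\}}}{|x-y|^{d}}
\qquad\text{and}\qquad
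\Big(\frac{t}{|x-y|}\Big)^{\beta}\frac{\mathbf{1}_{\{|x-y|\geq t\}}}{|x-y|^{d}}
\]
define operators from $L^2(\sigma)$ to $L^2(\omega)$ of norm at most $C_\beta\sqrt A$.
\end{lemma}

\begin{proof}
Tile $\mathbb{R}^n$ by cubes of side a small fixed multiple of $t$. The kernel $t^{-d}\mathbf{1}_{\{t\leq|x-y|\leq2t\}}$ couples each tile $q$ to boundedly many tiles $q'$, all at distance comparable to $t$, and $|q|_\omega|q'|_\sigma\lesssim At^{2d}$. So its norm is $O(\sqrt A)$. Now sum over dyadic annuli.
\end{proof}

In particular, replacing our truncations by sharp or tangent line truncations changes $\mathfrak{N},\mathfrak{T},\mathfrak{T}^*$ by $O(\sqrt A)$.

\begin{theorem}\label{positive}
Let $0\leq\alpha<n$, and let $K$ be smooth of order $\kappa\in(0,1]$. Suppose that either
\[
\text{\rm(i) } s=\kappa=d,\qquad\text{or}\qquad\text{\rm(ii) } 0<s<\kappa .
\]
Then for all locally finite positive Borel measures $\sigma,\omega$,
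\[
\mathfrak{N}\leq C\big(\sqrt{A}+\mathfrak{T}+\mathfrak{T}^*\big),
\]
where $C$ depends only on $n,\alpha,s,\kappa,\eta$ and the smoothness bound of $K$.
\end{theorem}

\begin{proof}
Assume that the right side is finite. Fix one truncation, and from now on let $K$ denote the truncated kernel and $\mathfrak{N}$ its norm. This kernel is smooth of order $\kappa$ uniformly in the truncation, and $\mathfrak{N}<\infty$ by Lemma \ref{annuli}. If $v$ is supported in a cube $J$ with $\int v\,d\omega=0$, and $u$ is supported at distance at least $\ell(J)$ from $J$, then
\begin{equation}\label{cancel}
|\langle T_\sigma u,v\rangle_\omega|\lesssim\ell(J)^\kappa\iint\frac{|u(y)||v(x)|}{|x-y|^{d+\kappa}}\,d\sigma(y)\,d\omega(x).
\end{equation}

\medskip\noindent\textbf{Random grids:}
Let $\mathcal{D}^\sigma,\mathcal{D}^\omega$ be independent random dyadic grids. Each consists of the cubes $2^k([0,1)^n+z)+\sum_{j<k}2^j\xi_j$, with $k\in\mathbb{Z}$, $z\in\mathbb{Z}^n$ and independent uniform $\xi_j\in\{0,1\}^n$. Put
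\[
\varepsilon=\frac{\kappa}{2(d+\kappa)}<\frac12,
\]
and let $r$ be a large integer. A cube $J$ of either grid is \emph{good} if
\[
\dist(J,\partial R)\geq\ell(J)^\varepsilon\ell(R)^{1-\varepsilon}
\quad\text{for all }R\in\mathcal{D}^\sigma\cup\mathcal{D}^\omega\text{ with }\ell(R)\geq2^r\ell(J),
\]
and \emph{bad} otherwise. Given the $\xi_j$ of its own grid with $2^j<\ell(J)$, the probability that $J$ is bad is at most $C\sum_{k\geq r}2^{-\varepsilon k}\leq C2^{-\varepsilon r}$. Constants written $C$ are independent of $r$ and of the parameter $\tau$ below. Those implicit in $\lesssim$ may depend on both.

Let $f\in L^2(\sigma)$ and $g\in L^2(\omega)$ have norm one and compact support. Let $L$ be a power of $2$ exceeding the diameter of the union of the supports. Write $f_S$ for the $\sigma$-average of $f$ on $S$, and set $f_S=0$ if $|S|_\sigma=0$. For $I\in\mathcal{D}^\sigma$ put
\[
\triangle_I^\sigma f=\sum_{S\text{ child of }I}(f_S-f_I)\mathbf{1}_S,
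\]
except that for $\ell(I)=L$ we do not subtract $f_I$. Then $f=\sum_{\ell(I)\leq L}\triangle_I^\sigma f$ is an orthogonal sum. Expand $g$ likewise in $\mathcal{D}^\omega$, and let $f_{\rm good},g_{\rm good}$ be the sums over good cubes. Then $\mathbb{E}\|f-f_{\rm good}\|^2+\mathbb{E}\|g-g_{\rm good}\|^2\leq C2^{-\varepsilon r}$, and so
\begin{equation}\label{goodbad}
|\langle T_\sigma f,g\rangle_\omega|\leq\mathbb{E}\Big|\sum_{I,J\text{ good}}\langle T_\sigma\triangle_I^\sigma f,\triangle_J^\omega g\rangle_\omega\Big|+C2^{-\varepsilon r/2}\mathfrak{N}.
\end{equation}
Since $T_\sigma$ is bounded, we may discard all cubes below an arbitrarily small side length. The sums are then finite.

\medskip\noindent\textbf{Cubes of comparable size:}
Fix side lengths $t,t'$ with $2^{-r}\leq t/t'\leq2^r$. Let $u$ be the sum of $\triangle_I^\sigma f$ over good $I$ of side $t$, and $v$ the sum of $\triangle_J^\omega g$ over good $J$ of side $t'$. For a small $\tau>0$ put
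\[
h=\tau\min(t,t'),\quad t_0=4\max(t,t'),\quad
\zeta=\prod_{i=1}^n\Big(1-\frac{|x_i-y_i|}{h}\Big)_+,\quad\theta=\eta\Big(\frac{|x-y|}{t_0}\Big),
\]
and split $K=K(1-\theta)+K(\theta-\zeta)+K\zeta$.

If $t'=L$, the first piece contributes nothing to $\langle T_\sigma u,v\rangle_\omega$, because of the supports. Otherwise $v$ has mean zero on each $J$. As in \eqref{cancel}, the first piece may then be replaced by $Ct_0^\kappa|x-y|^{-d-\kappa}\mathbf{1}_{\{|x-y|\geq t_0/2\}}$. The second piece is at most $Ch^{-1}|x-y|^{1-d}\mathbf{1}_{\{0<|x-y|\leq2t_0\}}$. By Lemma \ref{annuli}, the two together contribute $\lesssim\sqrt A\|u\|\|v\|$.

Next, $\zeta$ is the probability that $x$ and $y$ lie in the same cube $q$ of a uniformly translated mesh of side $h$. So the third piece contributes the average, over such meshes, of
\[
\sum_q\langle T_\sigma(u\mathbf{1}_q),v\mathbf{1}_q\rangle_\omega .
\]
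If $q$ lies in a cube of $\mathcal{D}^\omega$ of side $t'/2$, then $v$ is constant on $q$ and dual testing applies. Every other $q$ lies in the set $Z$ of points within distance $h$ of the boundary of such a cube. Hence the sum is at most
\[
\mathfrak{T}^*\|u\|\|v\|+\mathfrak{N}\|u\mathbf{1}_Z\|\|v\|.
\]
A given point belongs to $Z$ with probability at most $4n\tau$. Also $|u|\leq|\sum_{\ell(I)=t}\triangle_I^\sigma f|$, and this majorant does not depend on $\mathcal{D}^\omega$. Summing in $t,t'$ by Cauchy--Schwarz, the pairs of comparable size contribute to \eqref{goodbad} at most
\begin{equation}\label{comparable}
C_{r,\tau}\big(\sqrt A+\mathfrak{T}^*\big)+Cr\sqrt\tau\,\mathfrak{N}.
\end{equation}

\medskip\noindent\textbf{Cubes of very different size:}
By symmetry it suffices to treat the pairs with $\ell(J)<2^{-r}\ell(I)$. Replace $f$ by $f_{\rm good}$, and write $\triangle_I^\sigma f=\sum a_S\mathbf{1}_S$, summed over the children $S$ of $I$. Then $\sum_S|a_S|^2|S|_\sigma\leq1$, and we must bound
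\[
\sum_{J\text{ good}}\ \sum_{S:\,\ell(S)\geq2^r\ell(J)}a_S\langle T_\sigma\mathbf{1}_S,\triangle_J^\omega g\rangle_\omega .
\]
If $\ell(S)=2^k\ell(J)$, goodness shows that either $J\subset S$ or $\dist(J,S)\geq2^{-\varepsilon k}\ell(S)$. By \eqref{cancel} and Lemma \ref{annuli}, the pairs of the second kind with $\ell(S)=t$ and $\ell(J)=2^{-k}t$ contribute
\[
\lesssim2^{-k\kappa(1-\varepsilon)}\sqrt A\,\Big\|\sum_{\ell(S)=t}a_S\mathbf{1}_S\Big\|\,\Big\|\sum_{\ell(J)=2^{-k}t}\triangle_J^\omega g\Big\|.
\]
The sum over $t$ and $k$ is $\lesssim\sqrt A$.

For the nested pairs, let $\widehat J\in\mathcal{D}^\sigma$ be the cube of side $2^r\ell(J)$ that contains $J$. The operators
\[
\mathsf{P}_Q\equiv\sum_{J\text{ good}:\ \widehat J=Q}\triangle_J^\omega,\qquad Q\in\mathcal{D}^\sigma,\quad\ell(Q)\leq L/2,
\]
are mutually orthogonal projections, and $\mathsf{P}_Q$ maps into functions supported in $Q$. For $Q\subsetneq R$ let $R_Q$ be the child of $R$ that contains $Q$. If $Q_0\supset Q$ has side $L/2$, summation by parts gives
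\[
\mathsf{P}_QT_\sigma\Big(\sum_{Q\subset S\subset Q_0}a_S\mathbf{1}_S\Big)
=\mathsf{P}_QT_\sigma\Big(f_Q\mathbf{1}_Q+\sum_{Q\subsetneq R\subset Q_0}f_R\mathbf{1}_{R\setminus R_Q}\Big)\equiv\Theta_Q .
\]
So the nested pairs sum to $\sum_{Q_0}\sum_{Q\subset Q_0}\langle\Theta_Q,\mathsf{P}_Qg\rangle_\omega$. In the appendix we prove
\begin{equation}\label{square}
\sum_{Q\subset Q_0}\|\Theta_Q\|_{L^2(\omega)}^2\lesssim(A+\mathfrak{T}^2)\int_{Q_0}|f|^2d\sigma .
\end{equation}
Thus the nested pairs contribute $\lesssim\sqrt A+\mathfrak{T}$.

Finally, choose $r$ large and then $\tau$ small, so that the multiples of $\mathfrak{N}$ in \eqref{goodbad} and \eqref{comparable} add up to at most $\mathfrak{N}/2$. Take the supremum over $f,g$ and absorb this term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Here $d\leq1$, so a standard kernel is smooth of order $d$, and Theorem \ref{positive}(i) gives the upper bound. Clearly $\mathfrak{T},\mathfrak{T}^*\leq\mathfrak{N}$. The necessity of the $\mathcal{A}_2^\alpha$ conditions for strongly elliptic operators is in \cite[Section 4]{SaShUr4}; here is a short proof for our truncations.

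Let $\Lambda$ be a large constant and $c_Q$ the center of $Q$. For $x\in Q$ and $y\in(c_Q+\overline V)\setminus\Lambda Q$, smoothness shows that $K^V(x,y)$ has constant sign and size $\gtrsim D(y,Q)^{-d}$. Testing on $D(\cdot,Q)^{-d}$, restricted to bounded parts of these regions, gives
\[
|Q|_\omega\int_{\mathbb{R}^n\setminus\Lambda Q}D(y,Q)^{-2d}d\sigma(y)\lesssim\mathfrak{N}^2 .
\]
The proof of Lemma \ref{annuli} needs only this bound. Its case $\beta=d$, tested on $\mathbf{1}_{\Lambda Q\setminus Q}$ and $\mathbf{1}_Q$, gives $|Q|_\omega|\Lambda Q\setminus Q|_\sigma\lesssim\mathfrak{N}^2\ell(Q)^{2d}$. Hence $\mathcal{A}_2^\alpha\lesssim\mathfrak{N}^2$, and the dual bound is symmetric.
\end{proof}

\section{Failure of the $T1$ theorem}

The next theorem gives Theorem \ref{main}(2) on taking $1<\kappa<d$. It also shows that the order of smoothness in Theorem \ref{positive}(i) cannot be lowered. For example, when $n=1$ and $\alpha=0$, Lipschitz smoothness suffices and no H\"older exponent below $1$ does.

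\begin{theorem}\label{negative}
Let $0\leq\alpha<n$ and $0<\kappa<d$. There are a strongly elliptic vector of kernels, smooth of order $\kappa$, and locally finite measures $\sigma,\omega$ without common point masses, with the following properties. Both $\mathcal{A}_2^\alpha$ conditions hold, even without holes. Every component satisfies
\[
\int_{\mathbb{R}^n}|T_\sigma\mathbf{1}_Q|^2d\omega\lesssim|Q|_\sigma,\qquad
\int_{\mathbb{R}^n}|T^*_\omega\mathbf{1}_Q|^2d\sigma\lesssim|Q|_\omega
\]
for all bounded convex Borel sets $Q$ and all truncations. Yet $\mathfrak{N}=\infty$.
\end{theorem}

These global testing conditions imply weak boundedness by Cauchy--Schwarz. Placing mass in the gaps of a Cantor set goes back to \cite{LaSaUr}, and the flattened kernel below is borrowed from \cite{SaShUr6}.

\begin{proof}
Both measures will live on the $x_1$-axis, which we identify with $\mathbb{R}$. Convex sets meet it in intervals, so we need only consider intervals $I$.

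Choose a smooth $\psi>0$ on $(0,\infty)$ with $\psi(2t)=2^{-d}\psi(t)$ and $\psi=1$ on $[\frac78,\frac98]$. With $\|z\|$ the Euclidean norm, the convolution kernel
\[
\mathbf{E}(z)=\psi(\|z\|)\,z/\|z\|
\]
is smooth of every order and strongly elliptic. Our vector is $(\mathbf{E},K)$, where $K$ is a scalar kernel built below.

\medskip\noindent\textbf{Construction of the measures:}
We define finite sums of point masses $\sigma_m,\omega_m$ in $(-2,2)$, starting from $\sigma_0=\delta_0$ and $\omega_0=\delta_1$. Each $\sigma_m$ is a probability measure. The atoms alternate, so that each atom $y$ of $\sigma_m$ is followed on the right by an atom $y'$ of $\omega_m$.

Given $\sigma_m,\omega_m$, choose $\Phi_m\in C_c^\infty((-2,2)^n)$ with
\[
\Phi_m(y')=\sqrt{\sigma_m(\{y\})/\omega_m(\{y'\})}.
\]
Let $\rho,\lambda\leq2^{-6}$ be powers of $2$, and put
\[
N=\big\lceil\rho^{-d-\kappa}\|\Phi_m\|_{C^\kappa}\big\rceil,\qquad
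\gamma=2N\rho^{2d}\omega_m(\mathbb{R}).
\]
Because $\kappa<d$, we can fix $\rho$ so small that $\gamma\leq4^{-m}$. We then take $\lambda$ sufficiently small in terms of all earlier choices.

Form a binary tree of intervals $R=[c_R-2\ell_R,c_R+2\ell_R]$, in generations $k=0,\dots,2N-1$, with $\ell_R=\lambda^k$. The root is $[-2,2]$, and the children $R_\pm$ of $R$ are centered at $c_R\pm\ell_R$. In the last generation $R_\pm$ are empty. Set
\[
h_R=\rho\ell_R,\quad\phi_R(x)=c_R+h_Rx,\quad B_R=\phi_R((-2,2)),\quad\nu_R=\frac{2^{-k}}{2N}.
\]
On each $B_R$ place the images of $\sigma_m$ and $\omega_m$ under $\phi_R$, multiplied by $\nu_R$ and $h_R^{2d}/\nu_R$ respectively. We call $B_R$ a \emph{copy}. The sums over $R$ are $\sigma_{m+1}$ and $\omega_{m+1}$. Dropping the subscript $m+1$, we have
\begin{equation}\label{masses}
|R|_\sigma\leq2^{-k},\qquad|B_R|_\omega=\gamma2^k\ell_R^{2d},\qquad|R|_\omega\leq2|B_R|_\omega .
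\end{equation}
Each generation carries $\sigma$-mass $1/2N$. Call $R$ \emph{early} if $k<N$, and \emph{late} otherwise.

\medskip\noindent\textbf{Construction of the kernel:}
Let $\chi$ be smooth on $\mathbb{R}^n$, equal to $1$ for $|y|\leq\frac18$ and to $0$ for $|y|\geq\frac14$. Put $K_0=0$ and
\begin{align*}
K_{m+1}(x,y)&=\sum_R\pm h_R^{-d}K_m(\phi_R^{-1}x,\phi_R^{-1}y)+\sum_{R\text{ early}}k_R(x,y),\\
k_R(x,y)&=\frac{\nu_R}{|R_-|_\sigma}\,h_R^{-d}\,\Phi_m(\phi_R^{-1}x)\,\chi\Big(\frac{y-c_{R_-}}{\ell_R}\Big),
\end{align*}
with the minus sign for early $R$ and the plus sign for late $R$.

On the support of $k_R$ we have $|x-y|\approx\ell_R$. For early $R$ we have $\nu_R/|R_-|_\sigma\leq2/N$, so the choice of $N$ bounds the $C^\kappa$ norm of $\ell_R^dk_R(\ell_R\,\cdot,\ell_R\,\cdot)$ independently of $m$. Unwinding the recursion, $K_m$ is a sum of rescaled terms of this kind. Those whose $x$-support contains a given point have geometrically decreasing scales, so their supports in $(x,y)$ have bounded overlap. Thus $K_m$ is smooth of order $\kappa$, uniformly in $m$.

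By induction,
\begin{equation}\label{model}
\int K_m(y',z)f(z)\,d\sigma_m(z)=\Phi_m(y')\,\mathcal{S}_mf(y),
\end{equation}
where $\mathcal{S}_0=0$ and, on $B_R$,
\[
(\mathcal{S}_{m+1}f)\circ\phi_R=
\begin{cases}
f_{R_-}-\mathcal{S}_m(f\circ\phi_R),&R\text{ early},\\
\mathcal{S}_m(f\circ\phi_R),&R\text{ late}.
\end{cases}
\]
The $L^2(\omega_m)$ norm of \eqref{model} equals $\|\mathcal{S}_mf\|_{L^2(\sigma_m)}$. Note that $\mathcal{S}_m1$ takes only the values $0$ and $1$, and has mean $\frac12$ for $m\geq1$.

\medskip\noindent\textbf{The norms are unbounded:}
Let $f_0=0$. Define $f_{m+1}\circ\phi_R=1+f_m$ for late $R$, and $f_{m+1}\circ\phi_R=-1-f_m$ for early $R$. Then $f_m$ has mean zero and $\|f_m\|^2_{L^2(\sigma_m)}=m$. For early $R$ the average of $f_{m+1}$ on $R_-$ is nonnegative, since $R_-$ contains more late than early generations. Hence
\[
\int\mathcal{S}_{m+1}f_{m+1}\,d\sigma_{m+1}\geq\int\mathcal{S}_m1\,d\sigma_m+\int\mathcal{S}_mf_m\,d\sigma_m .
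\]
It follows that $\int\mathcal{S}_mf_m\,d\sigma_m\geq(m-1)/2$. So the operator with kernel $K_m$ has norm at least $(m-1)/(2\sqrt m)$.

\medskip\noindent\textbf{Forward testing for $K_m$:}
The value $\mathcal{S}_mf(y)$ depends only on the values of $f$ to the left of $y$. We claim that $|\mathcal{S}_m\mathbf{1}_I(y)|\leq1$ for $y\in I$. In the inductive step we need only consider $y\in B_R$ with $R$ early and $I\cap R_-\neq\emptyset$. Then $I$ contains the part of $B_R$ to the left of $y$. So $\mathcal{S}_{m+1}\mathbf{1}_I(y)$ is a number in $[0,1]$ minus a value of $\mathcal{S}_m1$, and the claim follows.

If $y'\in I$ and $y\notin I$, then $\mathcal{S}_m\mathbf{1}_I(y)=0$. By \eqref{model}, the untruncated kernel $K_m$ therefore has $\mathfrak{T}\leq1$.

\medskip\noindent\textbf{The remaining conditions:}
For the pair $(\sigma_m,\omega_m)$ let $a_m,b_m,e_m$ be the best constants in
\begin{gather*}
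|I|_\omega\int\frac{d\sigma(y)}{D(y,I)^{2d}}+|I|_\sigma\int\frac{d\omega(x)}{D(x,I)^{2d}}\leq a_m,\\
\Big\|\int_I\frac{d\omega(x)}{|x-\cdot|^d}\Big\|_{L^2(\sigma)}\leq b_m|I|_\omega^{1/2},\qquad
\|\mathbf{E}*(\mathbf{1}_I\sigma)\|_{L^2(\omega)}\leq e_m|I|_\sigma^{1/2}.
\end{gather*}
They are finite for $m=0$, and they are invariant under the rescaling that produces a copy. We show that each increases by at most $C2^{-m}$ from $m$ to $m+1$.

For $a_{m+1}$, let $R$, of generation $k$, be the smallest tree interval containing all copies that meet $I$. Then $I$ meets $B_R$. The pairs $(x,y)\in B_R\times B_R$ contribute at most $a_m$. For any other pair, let $R'$ be the smallest tree interval containing $R$ and both points. The relevant value of $D$ is then $\gtrsim\ell_{R'}$. Indeed, either the two points are that far apart, or $R'=R$ and $I$ meets both $B_R$ and a child of $R$. By \eqref{masses}, these pairs contribute
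\[
\lesssim\sum_{R'\supset R}\frac{|R|_\omega|R'|_\sigma+|R|_\sigma|R'|_\omega}{\ell_{R'}^{2d}}
\lesssim\gamma\sum_{i\geq0}\big((2\lambda^{2d})^i+2^{-i}\big)\lesssim\gamma .
\]

For $b_{m+1}$ and $e_{m+1}$, split the pairs with $x\in B_R$ into three classes: $y\in B_R$, $y\in R_\pm$, and $y\notin R$. The first class contributes at most $b_m$, respectively $e_m$, because the copies are disjoint. In the third class $|x-y|\gtrsim\ell_R/\lambda$. There the kernel $|x-y|^{-d}$ has squared Hilbert--Schmidt norm $\lesssim\sum_R\gamma2^k\lambda^{2d}$, which is at most $4^{-m}$ for small $\lambda$. It remains to treat the second class.

For $b_{m+1}$, by \eqref{masses} the second class gives a function of norm
\[
\lesssim\sum_R|I\cap B_R|_\omega\,\ell_R^{-d}|R|_\sigma^{1/2}\leq\sqrt\gamma\sum_R|I\cap B_R|_\omega^{1/2}\leq4\sqrt\gamma\,|I|_\omega^{1/2}.
\]
To see the last step, note that at most two copies are cut by the endpoints of $I$. Among the copies contained in $I$ there is a unique one of least generation, and for small $\lambda$ its term exceeds the sum of the terms of all the others.

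For $e_{m+1}$, the flatness of $\psi$ shows that on $B_R$ the second class gives a constant of size
\[
\ell_R^{-d}\,\big||I\cap R_-|_\sigma-|I\cap R_+|_\sigma\big|.
\]
This vanishes unless $R$ contains an endpoint of $I$, which happens for at most two intervals in each generation. The squared $L^2(\omega)$ norm is therefore at most
\[
2\gamma\sum_k2^k\min(|I|_\sigma,2^{-k})^2\lesssim\gamma|I|_\sigma .
\]
Thus $a_m,b_m,e_m$ are bounded uniformly in $m$.

\medskip\noindent\textbf{Conclusion:}
Translate the triples $(\sigma_m,\omega_m,K_m)$ along the axis to blocks whose mutual distances $d_{mm'}$ satisfy $\sum_{m\neq m'}\omega_m(\mathbb{R})d_{mm'}^{-2d}\leq1$. Let $\sigma,\omega,K$ be the sums. Between different blocks the kernel $|x-y|^{-d}$ has Hilbert--Schmidt norm at most $1$. If $I$ meets several blocks, then for each block $m$ that it meets we have $\ell(I)\geq d_{mm'}$ for some $m'$. Hence all the bounds above persist, and $\mathfrak{N}=\infty$.

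The bound on $b_m$ gives global dual testing for every component and every truncation. For forward testing, the kernel $|x-y|^{-d}\big|\eta(|x-y|/t)-(1-|x-y|/t)_+\big|$ is controlled by Lemma \ref{annuli}. Multiplying a kernel by $(1-|x-y|/t)_+$ amounts to averaging its restrictions to $\bigcup_qq\times q$ over meshes of intervals $q$ of length $t$. Since each $I\cap q$ is an interval, local forward testing passes to all truncations.

Finally, restrict $|x-y|^{-d}$ to points on opposite sides of an endpoint of $I$. The result is dominated by a sum of Hardy operators and their adjoints. By Muckenhoupt's theorem \cite{Muc}, the operator $f\mapsto\int_{[0,x]}f\,d\mu$ maps $L^2(\mu)$ to $L^2(\nu)$ with squared norm at most $C\sup_t\mu([0,t])\nu([t,\infty))$. In our case these suprema are controlled by the $\mathcal{A}_2^\alpha$ constants without holes. So forward testing is global as well.
\end{proof}

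\begin{remark}
For the failure of energy reversal alone, the great circle hypothesis of \cite[Corollary 1]{SaShUr2} is not needed. Let $n\geq2$, and let $T$ be convolution with any kernel that is $O(|z|^{-d})$. Let $\omega$ consist of two point masses $x,z$ in a cube $J$. Let $\mu$ be arclength on a distant segment parallel to $x-z$, with fixed midpoint and length $M$. Then $T\mu(x)-T\mu(z)=O(M^{-d})$, while the Poisson integral of $\mu$ at $J$ increases with $M$. For the Riesz transforms this use of translation invariance appears in \cite{LaWi}.
\end{remark}

\section{Appendix}

We prove \eqref{square}. The cubes $Q,R,S,W$ below belong to $\mathcal{D}^\sigma$ and lie in $Q_0$. We take $f$ to be supported in $Q_0$, and recall that $\triangle_S^\sigma f=0$ for bad $S$. Define
\[
P_Q(E)\equiv\int_E\frac{d\sigma(y)}{D(y,Q)^{d+\kappa}},\qquad p(Q)\equiv P_Q(Q_0\setminus Q).
\]
Both quantities increase when $Q$ shrinks. Put $w_Q=\ell(Q)^{2\kappa}|Q|_\omega$ if $Q=\widehat J$ for some good $J$, and $w_Q=0$ otherwise. By \eqref{cancel} and goodness,
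\begin{equation}\label{far}
\|\mathsf{P}_QT_\sigma\mathbf{1}_E\|\lesssim\sqrt{w_Q}\,P_Q(E),\qquad E\subset Q_0\setminus Q.
\end{equation}
By orthogonality and testing,
\begin{equation}\label{test}
\sum_{Q\subset S}\|\mathsf{P}_QT_\sigma\mathbf{1}_S\|^2\leq\mathfrak{T}^2|S|_\sigma .
\end{equation}

Say that $R\subset S$ \emph{touches} $\partial S$ if $\dist(R,\partial S)=0$. If $W\subset S$ does not touch $\partial S$, then $\dist(W,\partial S)\geq\ell(W)$. Consequently
\begin{equation}\label{whitney}
P_Q(E)\leq2^{d+\kappa}P_W(E)\qquad\text{for }Q\subset W\text{ and }E\subset Q_0\setminus S.
\end{equation}
Let $m(R)$ be the number of cubes $S\supsetneq R$ whose boundary $R$ touches. These are the first $m(R)$ ancestors of $R$.

Suppose that $w_Q>0$ and that $Q$ lies $k\geq0$ generations below $R$. Then
\begin{equation}\label{goodness}
m(R)\leq k+r,\qquad D(y,Q)^{-d-\kappa}\lesssim2^{\kappa k/2}D(y,R)^{-d-\kappa}\quad\text{for }y\notin R.
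\end{equation}
Indeed, let $J$ be good with $\widehat J=Q$. Goodness relative to the ancestor of $R$ of order $m=m(R)$ gives $2^{-\varepsilon(k+m+r)}\leq2^{-m}$, which yields the first bound. Goodness relative to $R$ gives $D(y,Q)\geq2^{-\varepsilon(k+r)}\ell(R)$. This yields the second bound, since $\varepsilon(d+\kappa)=\kappa/2$.

The first lemma contains the mixed estimates. Put
\[
\mu_R\equiv\ell(R)^{\kappa-d}\sum_{R'\text{ child of }R}|R\setminus R'|_\sigma\,|R'|_\omega .
\]

\begin{lemma}\label{mixed}
For all $R$, $S$ and $E\subset Q_0\setminus R$,
\begin{align}
p(S)\sum_{R\subset S}\mu_R&\lesssim A|S|_\sigma,\label{m1}\\
\sum_{Q\subsetneq R}w_QP_Q(R\setminus R_Q)&\lesssim\mu_R,\label{m2}\\
\sum_{Q\subsetneq R}w_QP_Q(R\setminus R_Q)P_Q(E)&\lesssim2^{-\kappa m(R)}\mu_RP_R(E),\label{m3}\\
\sum_{Q\subsetneq S}w_QP_Q(S\setminus Q)P_Q(Q_0\setminus S)&\lesssim A|S|_\sigma .\label{m4}
\end{align}
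\end{lemma}

\begin{proof}
Let $R_y$ be the child of $R$ containing $y$. Then
\[
\sum_{R\subset S}\mu_R=\int_S\ \sum_{R:\,y\in R\subset S}\ell(R)^{\kappa-d}|R\setminus R_y|_\omega\,d\sigma(y).
\]
For fixed $y$ the sets $R\setminus R_y$ are disjoint. So in case (i) of Theorem \ref{positive} the inner sum is at most $|S|_\omega$, and $p(S)|S|_\omega\leq A$. In case (ii),
\[
p(S)\,\ell(R)^{\kappa-d}|R|_\omega
\leq\frac{\ell(R)^{\kappa-d}|R|_\omega}{\ell(S)^{\kappa-s}}\int_{\mathbb{R}^n\setminus R}\frac{d\sigma(z)}{D(z,R)^{d+s}}
\leq A\Big(\frac{\ell(R)}{\ell(S)}\Big)^{\kappa-s},
\]
and these terms are summable along the cubes containing $y$. This proves \eqref{m1}.

Next consider the cubes $Q$ with $w_Q>0$ that lie $k$ generations below $R$, inside a given child $R'$. Their weights $w_Q$ sum to at most $2^{-2\kappa k}\ell(R)^{2\kappa}|R'|_\omega$. By \eqref{goodness}, applied to $R'$ and to $R$,
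\[
P_Q(R\setminus R')\lesssim2^{\kappa k/2}\ell(R)^{-d-\kappa}|R\setminus R'|_\sigma,\qquad
P_Q(E)\lesssim2^{\kappa k/2}P_R(E).
\]
Summing over $R'$ and over $k\geq\max(1,m(R)-r)$ gives \eqref{m2} and \eqref{m3}.

For \eqref{m4}, write $S\setminus Q$ as the disjoint union of the sets $R\setminus R_Q$ with $Q\subsetneq R\subset S$. By \eqref{m3}, the left side of \eqref{m4} is
\[
\lesssim\sum_{R\subset S}2^{-\kappa m(R)}\mu_RP_R(Q_0\setminus S).
\]
If $R$ touches $\partial S$ and lies $i$ generations below $S$, then $m(R)\geq i$. By \eqref{m1} its term is $\lesssim2^{-\kappa i}A|R|_\sigma$, and these terms sum to $\lesssim A|S|_\sigma$. Every other $R$ lies in one of the maximal cubes $W\subset S$ that do not touch $\partial S$. By \eqref{whitney} and \eqref{m1}, the cubes $R\subset W$ contribute $\lesssim p(W)\sum_{R\subset W}\mu_R\lesssim A|W|_\sigma$. The cubes $W$ are disjoint, so \eqref{m4} follows.
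\end{proof}

When $p(Q)>0$, the numbers
\[
\lambda_Q(R)\equiv\frac{P_Q(R\setminus R_Q)}{p(Q)},\qquad Q\subsetneq R\subset Q_0,
\]
sum to $1$. We define the Poisson average of $f$, and the mean square deviation from $f_Q$, by
\[
\bar f_Q\equiv\sum_R\lambda_Q(R)f_R,\qquad V_Q\equiv\sum_R\lambda_Q(R)|f_Q-f_R|^2 .
\]
Say that $Q$ has \emph{level} $j$ if $2^j\leq p(Q)<2^{j+1}$. The second lemma needs a Carleson condition only within each level.

\begin{lemma}\label{levels}
Let $\beta_Q\geq0$ be defined for $p(Q)>0$. Suppose that for every $j$ and every cube $S$ of level $j$,
\begin{equation}\label{carleson}
\sum_{Q\subset S,\ Q\text{ of level }j}\beta_Q\leq|S|_\sigma .
\end{equation}
Then $\sum_Q2^{-\kappa m(Q)}\beta_QV_Q\lesssim\|f\|^2$.
\end{lemma}

\begin{proof}
By passing to maximal cubes of level $j$, we see that \eqref{carleson} holds for every cube $S$. Also $\beta_Q\leq|Q|_\sigma$, so we may ignore cubes of $\sigma$-measure zero. We split the pairs $(Q,R)$ in the sum into two classes.

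Suppose first that $Q$ touches $\partial R_Q$. Then $R$ is one of the first $m(Q)+1$ ancestors of $Q$. With $\pi^iQ$ denoting the ancestor of order $i$,
\[
|f_Q-f_R|^2\leq(m(Q)+1)\sum_{i=0}^{m(Q)}|f_{\pi^iQ}-f_{\pi^{i+1}Q}|^2 .
\]
For each $i$ we have $\sum_Q|Q|_\sigma|f_{\pi^iQ}-f_{\pi^{i+1}Q}|^2\leq\|f\|^2$. So these pairs contribute at most
\[
\sum_{i\geq0}\ \sup_{m\geq i}\,(m+1)2^{-\kappa m}\|f\|^2\lesssim\|f\|^2 .
\]

For the remaining pairs we drop the factor $2^{-\kappa m(Q)}$. Let $W=W(Q,R)$ be the largest cube with $Q\subset W\subset R_Q$ that does not touch $\partial R_Q$. For fixed $R$ these cubes form a disjoint family $\mathcal{W}(R)$. By \eqref{whitney},
\begin{equation}\label{weight}
P_Q(R\setminus R_Q)\lesssim P_W(R\setminus R_Q)\leq p(W),
\end{equation}
so we may assume $p(W)>0$. We use $|f_Q-f_R|^2\leq2|f_W-f_R|^2+2|f_Q-f_W|^2$.

\medskip\noindent\textbf{The terms $|f_W-f_R|^2$:}
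Cubes inside $W$ have level at least that of $W$. Summing \eqref{carleson} over these levels gives $p(W)\sum_{Q\subset W}\beta_Q/p(Q)\leq4|W|_\sigma$. By \eqref{weight}, these terms therefore contribute
\[
\lesssim\sum_R\sum_{W\in\mathcal{W}(R)}|W|_\sigma|f_W-f_R|^2 .
\]
On $W$ we have $f_W-f_R=\sum_{W\subsetneq S\subset R}\triangle_S^\sigma f$. Each such $S\neq R$ touches $\partial R_W$, and so is bad if $\ell(S)<2^{-r}\ell(R)$. Hence only $r+1$ generations of $S$ occur, and the last display is at most
\[
(r+1)\sum_R\ \sum_{S\subset R,\ \ell(S)\geq2^{-r}\ell(R)}\|\triangle_S^\sigma f\|^2\leq(r+1)^2\|f\|^2 .
\]

\medskip\noindent\textbf{The terms $|f_Q-f_W|^2$:}
Fix $Q$ of level $j$, and consider those $R$ for which $W(Q,R)$ has a given level $i\leq j$. Let $W_*$ be the smallest of the corresponding cubes $W(Q,R)$. The sets $R\setminus R_Q$ are disjoint and lie outside $W_*$. By \eqref{weight} and monotonicity, for these $R$,
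\[
\sum_R\lambda_Q(R)\lesssim\frac{p(W_*)}{p(Q)}\lesssim2^{i-j}.
\]
Let $F^l$ be the sum of $\triangle_S^\sigma f$ over the cubes $S$ of level $l$, so that $\sum_l\|F^l\|^2\leq\|f\|^2$. All cubes between $Q$ and $W$ have level between $i$ and $j$. Hence, with $M$ the dyadic maximal operator for $\sigma$,
\[
|f_Q-f_W|=\Big|\sum_{l=i}^j\big((F^l)_Q-(F^l)_W\big)\Big|\leq2\sum_{l=i}^j\inf_QMF^l .
\]
By Cauchy--Schwarz,
\[
\sum_R\lambda_Q(R)|f_Q-f_W|^2\lesssim\sum_{i\leq j}2^{i-j}(j-i+1)\sum_{l=i}^j\inf_Q(MF^l)^2
\lesssim\sum_{l\leq j}2^{(l-j)/2}\inf_Q(MF^l)^2 .
\]
Applying \eqref{carleson} to the level sets of $MF^l$ gives
\[
\sum_{Q\text{ of level }j}\beta_Q\inf_Q(MF^l)^2\leq\|MF^l\|^2\leq4\|F^l\|^2 .
\]
Summing over $j\geq l$ and then over $l$ completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{square}]
If $p(Q)=0$, then $|Q_0\setminus Q|_\sigma=0$ and $\Theta_Q=f_{Q_0}\mathsf{P}_QT_\sigma\mathbf{1}_{Q_0}$. These terms are controlled by \eqref{test}. For the other cubes we subtract the Poisson average:
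\begin{align*}
\Theta_Q&=\bar f_Q\,\mathsf{P}_QT_\sigma\mathbf{1}_{Q_0}
+(f_Q-\bar f_Q)\,\mathsf{P}_QT_\sigma\mathbf{1}_Q
+\sum_R(f_R-\bar f_Q)\,\mathsf{P}_QT_\sigma\mathbf{1}_{R\setminus R_Q}\\
&\equiv\Theta^1_Q+\Theta^2_Q+\Theta^3_Q .
\end{align*}

\medskip\noindent\textbf{The first term:}
By Jensen's inequality,
\[
\sum_Q\|\Theta_Q^1\|^2\leq\sum_Rc_R|f_R|^2,\qquad
c_R\equiv\sum_{Q\subsetneq R}\lambda_Q(R)\|\mathsf{P}_QT_\sigma\mathbf{1}_{Q_0}\|^2 .
\]
Fix $S$, and split $\mathbf{1}_{Q_0}=\mathbf{1}_S+\mathbf{1}_{Q_0\setminus S}$. Using \eqref{test}, \eqref{far}, the bound $P_Q(Q_0\setminus S)\leq p(Q)$, and then \eqref{m4}, we obtain
\begin{align*}
\sum_{R\subset S}c_R&=\sum_{Q\subsetneq S}\frac{P_Q(S\setminus Q)}{p(Q)}\|\mathsf{P}_QT_\sigma\mathbf{1}_{Q_0}\|^2\\
&\lesssim\mathfrak{T}^2|S|_\sigma+\sum_{Q\subsetneq S}w_QP_Q(S\setminus Q)P_Q(Q_0\setminus S)
\lesssim(\mathfrak{T}^2+A)|S|_\sigma .
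\end{align*}
The dyadic Carleson embedding theorem gives $\sum_Q\|\Theta_Q^1\|^2\lesssim(\mathfrak{T}^2+A)\|f\|^2$.

\medskip\noindent\textbf{The second term:}
We have $\|\Theta_Q^2\|^2\leq\beta_QV_Q$ with $\beta_Q=\|\mathsf{P}_QT_\sigma\mathbf{1}_Q\|^2$. By \eqref{goodness}, $m(Q)\leq r$ whenever $\beta_Q>0$. If $Q\subset S$ both have level $j$, then $P_Q(S\setminus Q)\leq p(Q)\leq2p(S)$. Write $\mathbf{1}_Q=\mathbf{1}_S-\mathbf{1}_{S\setminus Q}$, and use \eqref{test}, \eqref{far}, \eqref{m2} and \eqref{m1}:
\begin{align*}
\sum_{Q\subset S,\ Q\text{ of level }j}\beta_Q
&\lesssim\mathfrak{T}^2|S|_\sigma+p(S)\sum_{Q\subsetneq S}w_QP_Q(S\setminus Q)\\
&\lesssim\mathfrak{T}^2|S|_\sigma+p(S)\sum_{R\subset S}\mu_R\lesssim(\mathfrak{T}^2+A)|S|_\sigma .
\end{align*}
Lemma \ref{levels} gives $\sum_Q\|\Theta_Q^2\|^2\lesssim(\mathfrak{T}^2+A)\|f\|^2$.

\medskip\noindent\textbf{The third term:}
We use \eqref{far} and Cauchy--Schwarz, and then write the variance as a sum over pairs:
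\begin{align*}
\|\Theta_Q^3\|^2&\lesssim w_Q\,p(Q)^2\sum_R\lambda_Q(R)|f_R-\bar f_Q|^2\\
&=w_Q\sum_{Q\subsetneq R\subsetneq S}P_Q(R\setminus R_Q)\,P_Q(S\setminus S_R)\,|f_R-f_S|^2 .
\end{align*}
The diagonal $R=S$ has disappeared, and only mixed products remain. Summing in $Q$ by \eqref{m3}, with $E=S\setminus S_R$, gives
\[
\sum_Q\|\Theta_Q^3\|^2\lesssim\sum_{R:\,p(R)>0}2^{-\kappa m(R)}\mu_R\,p(R)\,V_R .
\]
By \eqref{m1}, the numbers $\mu_Rp(R)$ satisfy \eqref{carleson} up to a factor $\lesssim A$. So Lemma \ref{levels} bounds the right side by a multiple of $A\|f\|^2$.
\end{proof}

This establishes \eqref{square}, and with it Theorem \ref{positive}.

\end{document}
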